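\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hN}{\widehat{N}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\fj}{\mathfrak{j}}

\title[Character degrees and modular group algebras]
{Character degrees and modular group algebras of finite $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
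The group algebra of a finite $p$-group over a field of characteristic $p$
does not always determine the group. In this paper, we prove that for
$p\ge 17$ it determines the complex group algebra, that is, the degrees of
the irreducible characters with their multiplicities. No assumption is made
on the group or on the field. We first show that, up to a small error, two
group bases define the same grading by a common quotient, whose kernels have
a simple commutator structure. We then pass to characteristic zero one
central character at a time.
\end{abstract}

\maketitle

\section{Introduction}
Our aim is to recover the ordinary character degrees of a finite $p$-group
from its group algebra in characteristic $p$. This question arises from the
modular isomorphism problem, which is open for odd primes. Below we review
that problem, state the main result, and describe the two constructions on
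which the proof rests.

\subsection{The modular isomorphism problem}
Let $G$ and $H$ be finite $p$-groups and $k$ a field of characteristic $p$.
The modular isomorphism problem, which appears in Brauer's survey~\cite{Br},
asks whether an isomorphism of $k$-algebras
\begin{align}\label{intro:iso}
kG\cong kH
\end{align}
implies $G\cong H$. Over the $p$-adic integers the corresponding statement is
a theorem of Roggenkamp--Scott~\cite{RS} and Weiss~\cite{We}. Over $\Fp$ it
holds, for example, for abelian groups~\cite{De}, metacyclic
groups~\cite{Ba}, \cite{Sa2}, and groups of class two with elementary abelian
commutator subgroup~\cite{Sa1}. Recently Tuzzolo~\cite{Tu} treated the groups
of odd order with trivial $(p+1)$-st dimension subgroup. We refer
to~\cite{Ma} for a survey.

For $p=2$, Garc\'ia-Lucas--Margolis--del R\'io~\cite{GMR} found
counterexamples. They also show that (\ref{intro:iso}) need not lift to
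characteristic zero, answering~\cite[Question~4.9]{Li}. In fact
Margolis--Sakurai~\cite{MS} gave $2$-groups which satisfy (\ref{intro:iso})
and have non-isomorphic rational group algebras.

\subsection{Character degrees}
The coarsest object in characteristic zero which one may hope to recover
from $kG$ is the algebra $\mathbb{C}G$, or equivalently the multiset of the
degrees $\chi(1)$ for $\chi\in \mathrm{Irr}(G)$. The dimensions of $kG$, of
its center and of its abelianization give the three numbers
\begin{align*}
\sum_{\chi}\chi(1)^2, \quad |\mathrm{Irr}(G)|, \quad |\{\chi:\chi(1)=1\}|.
\end{align*}
To our knowledge, it was not known for any prime whether $kG$ determines all
the degrees. The following is our main result.

\begin{thm}\emph{(Theorem~\ref{thm:main})}\label{intro:main}
Let $p\ge 17$ be a prime, $k$ a field of characteristic $p$, and $G$, $H$
finite $p$-groups. If $kG\cong kH$ as $k$-algebras, then
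$\mathbb{C}G\cong \mathbb{C}H$.
\end{thm}

It follows that, for $p\ge 17$, nilpotent blocks which are Morita equivalent
in characteristic $p$ have the same number of characters of each height
(cf.~Corollary~\ref{cor:block}). The primes $p\le 13$ are not covered by our
argument, and we do not prove that $G\cong H$.

\subsection{Common gradings}
A normal subgroup $N\subset G$ gives a $G/N$-grading of $kG$. We say that $N$
is \textit{of cyclic type} if it is generated by elements $x$ for which the
subgroup $[x,N]$ is cyclic. An abelian normal subgroup $Z\subset G$ defines a
filtration $F_Z^{\bullet}$ of $kG$ by ideals
(cf.~Subsection~\ref{subsec:weight}). The first step is the following.

\begin{thm}\emph{(Theorem~\ref{thm:grading})}\label{intro:grading}
Suppose that (\ref{intro:iso}) holds, with $k$ finite and $p\ge 17$. After a
finite extension of $k$, there are normal subgroups $Z\subset N$ of $G$ and
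$Z'\subset M$ of $H$, an identification $G/N=H/M=P$, and an isomorphism of
$P$-graded algebras
\begin{align*}
kH/F^p_{Z'}\cong kG/F^p_Z .
\end{align*}
Here $N$ and $M$ are of cyclic type, and $Z$, $Z'$ are central in $N$, $M$
and contain all their elements of order $p$.
\end{thm}

We construct $P$ by successive extensions of order $p$. Each refinement of a
grading is encoded by a diagonal operator, and the operators coming from $G$
and from $H$ differ by a derivation. We show that this derivation is almost
inner, using the usual decomposition of derivations by conjugacy classes. The
way in which the augmentation matches the two extensions is in the spirit of
Whitcomb~\cite{Wh}, and the removal of the inner part is a form of Cartier
descent (cf.~\cite{Ka}).

\subsection{Passage to characteristic zero}
The ideal $F_Z^p$ is killed by the reduction modulo $p$ of each character of
the center of $N$. So Theorem~\ref{intro:grading} gives congruences between
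twisted group algebras over cyclotomic rings. We repeat this specialization
until the kernel has only scalars in its center, and then lift the congruence
by successive approximation, as in Maranda's theorem~\cite{Mar}. A
specialization may cost some precision, and their number is unbounded. The
point of the condition of cyclic type is that the losses do not accumulate.
The results are assembled by the Frobenius--Mednykh formula~\cite{Me}, which
counts homomorphisms from surface groups.

\subsection{Plan of the paper}
Section~\ref{sec:group} contains the group theory which we need. In
Section~\ref{sec:grading}, we give a criterion for refining a common grading.
In Section~\ref{sec:const}, we prove Theorem~\ref{intro:grading}. In
Section~\ref{sec:twist}, we compare twisted group algebras which are
congruent. In Section~\ref{sec:degree}, we prove Theorem~\ref{intro:main}.

\subsection{Notation and convention}
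Throughout, $p\ge 17$. Groups are finite $p$-groups and $k$ is a finite field
of characteristic $p$, unless stated otherwise. To \textit{enlarge} $k$ is to
replace it by a finite extension. We put $[x,y]=xyx^{-1}y^{-1}$. We write
$Z(N)$, $\Phi(N)$, $\gamma_i(N)$ and $N^{ab}$ for the center, the Frattini
subgroup, the lower central series and the abelianization of $N$, and
$\Omega_j(N)$ for the set of $x\in N$ with $x^{p^j}=1$. The augmentation of
$kN$ is denoted by $\varepsilon$, and its kernel by $I(N)$. A prime never
denotes a commutator subgroup.

\section{$p$-central groups}\label{sec:group}
A group is called \textit{$p$-central} if all its elements of order $p$ are
central. In this section, we give a criterion for such a group to be of
cyclic type.

\subsection{Powers and commutators}
The following two lemmas are known (cf.~Alperin~\cite{Al},
Buckley~\cite{Bu}). We prove them in the form in which they will be used.

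\begin{lem}\label{lem:alperin}
Let $N$ be normal in $G$, and let $B$ be maximal among the elementary abelian
subgroups of $N$ which are normal in $G$. Then $\Omega_1(C_N(B))=B$.
\end{lem}
\begin{proof}
Put $C=C_N(B)$, and suppose that $x_0\in C\setminus B$ has order $p$. Take a
chain $\langle x_0\rangle B=K_0\lhd K_1\lhd\cdots\lhd K_s=G$. Suppose that
$x_i\in (C\cap K_i)\setminus B$ has order $p$ and is central in $K_i$ modulo
$B$. The $K_{i+1}$-conjugates of $x_i$ have the same properties. Together
with $B$ they generate a normal subgroup $U$ of $K_{i+1}$ with
$[U,U]\subset B\subset Z(U)$. Since $p$ is odd, $U$ has exponent $p$. Choose
$x_{i+1}\in U\setminus B$ central in $K_{i+1}$ modulo $B$. At the end, the
subgroup $\langle x_s\rangle B$ contradicts the maximality of $B$.
\end{proof}

\begin{lem}\label{lem:power}
Let $N$ be $p$-central, and put $\Omega_j=\Omega_j(N)$.

(i) Each $\Omega_j$ is a subgroup, $N/\Omega_j$ is $p$-central, and
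$x\mapsto x^{p^j}$ induces an injective homomorphism
$\Omega_{j+1}/\Omega_j\to\Omega_1$.

(ii) If $[x,y]\in\Omega_{j+1}$, then
$[x^{p^j},y]=[x,y^{p^j}]=[x,y]^{p^j}$.
\end{lem}
\begin{proof}
If $c=[x,y]$ is central modulo $\Omega_1$, then
\begin{align}\label{eq:power}
[x^p,y]=c^p[x,c]^{p(p-1)/2}=c^p.
\end{align}
Suppose that $N/\Omega_1$ is not $p$-central. By Lemma~\ref{lem:alperin}, it
has a non-central element $x\Omega_1$ of order $p$ all of whose commutators
are central. As $x^p$ is central in $N$, (\ref{eq:power}) gives
$[x,N]\subset\Omega_1$, a contradiction. Hence
$[\Omega_2,N]\subset\Omega_1$, and the $p$-th power map is a homomorphism on
$\Omega_2$. Now (i) follows by induction. In (ii), induction applied to
$N/\Omega_1$ gives $[x^{p^{j-1}},y]\in[x,y]^{p^{j-1}}\Omega_1\subset\Omega_2$,
and we apply (\ref{eq:power}). The formula for $y^{p^j}$ is symmetric.
\end{proof}

In particular, if $x$ does not commute with $g$, then some power $y$ of $x$
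satisfies $1\neq[y,g]\in\Omega_1$.

\subsection{Ranks of elements}
Let $N$ be $p$-central. For $g\in N$, we set
\begin{align*}
X_g=\{x\in N:[x,g]\in\Omega_1\}, \quad B_g=\{[x,g]:x\in X_g\}.
\end{align*}
The map $x\mapsto[x,g]$ identifies $X_g/C_N(g)$ with the elementary abelian
group $B_g$. We denote the rank of $B_g$ by $r(g)$. If $[x,g^p]\in\Omega_1$,
then Lemma~\ref{lem:power} shows that $[x,g]\in\Omega_2$ and
$[x,g^p]=[x^p,g]$. Hence
\begin{align}\label{eq:rank}
r(g^p)\le r(g).
\end{align}

\begin{lem}\label{lem:rank}
Every subgroup $K\subset N$ is generated by $C_K(g)$ and at most $r(g)$
further elements. If $r(g)\le1$, then every non-empty generating set of $K$
contains an element $x$ with $K=\langle x\rangle C_K(g)$.
\end{lem}
\begin{proof}
Put $K_j=\{x\in K:[x,g]\in\Omega_j\}$, so that $K_0=C_K(g)$. By
Lemma~\ref{lem:power},
\begin{align*}
\beta_j\colon K_{j+1}\to B_g,\quad x\mapsto[x,g]^{p^j}=[x^{p^j},g]
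\end{align*}
is a homomorphism with kernel $K_j$, and $\beta_{j+1}(x)=\beta_j(x^p)$. So
the images of the $\beta_j$ form a decreasing flag. Take a basis of the image
of $\beta_0$ adapted to this flag, and lift each basis element under the last
$\beta_j$ whose image contains it. Suitable powers of these lifts generate
each $K_{j+1}/K_j$. If $r(g)\le 1$ and $K\ne K_0$, then any element outside
the largest proper $K_j$ serves as the lift.
\end{proof}

\subsection{Groups of cyclic type}
For $x\in N$, the subgroup $[x,N]$ generated by all $[x,y]$ is normal in $N$.

\begin{defi}
A group $N$ is of cyclic type if it is generated by elements $x$ such that
$[x,N]$ is cyclic.
\end{defi}

This property passes to quotients and to direct products. It holds for all
metacyclic groups, so it does not bound the nilpotency class.

\begin{lem}\label{lem:cyclic}
Let $N$ be of cyclic type.

(i) For each non-central $g\in N$, there is $y\in N$ such that $[y,N]$ is
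cyclic and $[y,g]$ is central of order $p$.

(ii) For each normal subgroup $L\subset N$, we have
$[[L,N],N]\subset\Phi(L)$.
\end{lem}
\begin{proof}
(i) Choose $x$ with $[x,N]$ cyclic and $[x,g]\ne1$. Then $x$ acts on $[x,N]$
by a power $\lambda\equiv 1 \bmod p$, and $[x^{p^i},g]$ is the
$(1+\lambda+\cdots+\lambda^{p^i-1})$-th power of $[x,g]$. This exponent has
$p$-adic valuation $i$. So $[x^{p^i},g]$ has order $p$ for some $i$. It is
central, since it lies in a cyclic normal subgroup.

(ii) If $[x,N]$ is cyclic, then $[L,x]$ lies in the cyclic normal subgroup
$L\cap[x,N]$, and $N$ acts trivially on the image of this subgroup in
$L/\Phi(L)$. Such elements $x$ generate $N$.
\end{proof}

\begin{defi}\label{defi:ess}
An element $g$ of a $p$-central group $N$ is essential if either
$r(g)\le1$, or $r(x)>r(g)$ for every $x\in N$ which does not commute with $g$.
\end{defi}

\begin{prop}\label{prop:ess}
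A $p$-central group which is generated by its essential elements is of cyclic
type.
\end{prop}
\begin{proof}
Take an essential element $g$ with $r(g)$ maximal. If $r(g)\ge2$, then some
essential $x$ does not commute with $g$, and so $r(x)>r(g)$. Therefore $N$ is
generated by elements of rank at most one.

Let $x$ be a non-central element of rank one. By Lemma~\ref{lem:rank}, we
have $N=\langle y\rangle C_N(x)$ with $r(y)\le 1$. Put $Q=\langle x,y\rangle$.
Then $[x,N]\subset[Q,Q]$, so it is enough to show that $[Q,Q]$ is cyclic. By
the same lemma, $Q=\langle y\rangle C_Q(x)=\langle x\rangle C_Q(y)$. Put
$z=[y,x]$. In $\overline{Q}=Q/\Phi([Q,Q])\gamma_4(Q)$ we have, for some $j$,
\begin{align*}
[z,x]=[y^j,x]=z^j[y,z]^{j(j-1)/2}.
\end{align*}
As $z\notin\gamma_3(\overline{Q})$, the integer $j$ is divisible by $p$, so
$[z,x]=1$ in $\overline{Q}$. Likewise $[z,y]=1$. Hence
$\gamma_3(Q)\subset\Phi([Q,Q])$, and $z$ generates $[Q,Q]$.
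\end{proof}

\section{Gradings of truncated group algebras}\label{sec:grading}
In this section, we show that a grading shared by two group algebras can be
refined if certain cocycles are almost coboundaries. We then verify this
condition in two cases.

\subsection{Weight filtrations}\label{subsec:weight}
Let $Z=\prod_i\langle z_i\rangle$ be abelian, with $z_i$ of order $q_i$. We
give the monomial $\prod_i(z_i-1)^{a_i}$ the \textit{weight} $\sum_i a_i/q_i$.
Let $F^n(kZ)$ be the span of the monomials of weight at least $n/p$. If
$z\in Z$ has order $q$, then $z-1$ only involves monomials of weight at least
$1/q$. So homomorphisms of abelian groups do not decrease weights, and the
filtration is independent of the choice of the $z_i$. If $Z$ is elementary
abelian, then $F^n(kZ)=I(Z)^n$.

If $Z$ is normal in $G$, we obtain the ideals $F^n=F^n_Z=F^n(kZ)kG$. We use
the same symbol for the induced filtrations on subspaces and quotients. Each
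$z_i-1$ has weight at most $1/p$, so a derivation with values in $F^m$ maps
$F^n(kZ)$ to $F^{n+m-1}$.

Let $B=\Omega_1(Z)$. The monomials with all $a_i<q_i/p$ form a basis of $kZ$
over $kB$. With respect to this basis, $F^{\bullet}(kZ)$ is a direct sum of
shifts of the $I(B)$-adic filtration. The ring $kB$ agrees with a polynomial
ring in degrees less than $p$. Hence for $1\neq b\in B$ and $v\in kG$,
\begin{align}\label{eq:div}
(b-1)v\in F^n,\ n\le p \quad\Longrightarrow\quad v\in F^{n-1}.
\end{align}

\begin{lem}\label{lem:ulm}
Let $Z$, $Z'$ be abelian. If there is a surjective algebra homomorphism
$kZ'\to kZ/F^2$, then $Z$ is isomorphic to a quotient of $Z'$.
\end{lem}
\begin{proof}
The subalgebra of $p^j$-th powers in $kZ/F^2$ is minimally generated by the
elements $(z_i-1)^{p^j}$ with $q_i>p^j$. It is a quotient of the group
algebra of $(Z')^{p^j}$. So the rank of $Z^{p^j}$ is at most that of
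$(Z')^{p^j}$ for every $j$.
\end{proof}

\subsection{Refinement of gradings}
Let $Z\subset N$ be normal subgroups of $G$, with $Z$ abelian. We put
\begin{align*}
P=G/N,\quad A=kG/F^K_Z,\quad 6\le K\le3p.
\end{align*}
The algebra $A$ is $P$-graded. Its identity component $A_N$ is the image of
$kN$.

\begin{defi}\label{defi:comp}
A comparison over $P$ consists of a surjection $H\to P$, whose kernel we
denote by $M$, and a surjective $P$-graded algebra homomorphism
$\varphi\colon kH\to A$, such that one of the following holds for all
$n\le K$:

(a) $Z$ is elementary abelian, and $\varphi^{-1}(F^n)=\varphi^{-1}(F^1)^n$.

(b) $\varphi^{-1}(F^n)=F^n_{Z'}$, where $Z'\subset M$ is an abelian normal
subgroup of $H$ with $\varphi(Z')\subset1+I(Z)A$.
\end{defi}

\begin{prop}\label{prop:refine}
Let $\varphi$ be a comparison over $P$, and let $\chi\colon N\to\Fp$ be a
non-zero $G$-invariant homomorphism vanishing on $Z$. Let
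$V\subset kN/F^{K-1}$ be the span of the $g\in N$ with $\chi(g)\ne0$, with
the conjugation action. Suppose that the maps
\begin{align}\label{eq:vanish}
H^1(\Gamma,V)\to H^1(\Gamma,V/F^4),\quad \Gamma=N,\ G
\end{align}
are zero. Then, after enlarging $k$, there is an automorphism $\alpha$ of $A$
such that $\alpha\varphi$ is a comparison over $G/\ker\chi$ of the same kind.
Moreover $\alpha$ preserves $F^{\bullet}$ and is inner modulo $F^1$.
\end{prop}
\begin{proof}
\textit{Step 1. Two diagonal operators.}
Extend $\chi$ to a function $G\to\Fp$ with $\chi(ng)=\chi(n)+\chi(g)$ for
$n\in N$. The number $\chi(g_1g_2)-\chi(g_1)-\chi(g_2)$ only depends on the
images $\sigma_1,\sigma_2\in P$ of $g_1,g_2$; call it $e(\sigma_1,\sigma_2)$.
The operator $D(g)=\chi(g)g$ on $A$ preserves $F^{\bullet}$. It satisfies
$D^p=D$ and
\begin{align}\label{eq:leibniz}
D(xy)=D(x)y+xD(y)+e(\sigma_1,\sigma_2)xy
\end{align}
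for $x,y$ of degrees $\sigma_1,\sigma_2$. The last term vanishes if $x$ or $y$
lies in $A_N$. For $h\in H$ put $\chi'(h)=\varepsilon D\varphi(h)$, and define
$D'$ on $kH$ by $D'(h)=\chi'(h)h$. Applying $\varepsilon$ to
(\ref{eq:leibniz}), we see that $D'$ also satisfies (\ref{eq:leibniz}), with
the same $e$. By (a) or (b), $D'$ induces a map $A\to A/F^{K-1}$. So
\begin{align*}
\delta=D'-D\colon A\to A/F^{K-1}
\end{align*}
is a $P$-graded derivation, and $\varepsilon\delta=0$.

The map $g\mapsto\delta(g)g^{-1}$ is a cocycle of $G$ with values in
$kN/F^{K-1}$. Decomposing it by the values of $\chi$, we write
$\delta=\sum_{i\in\Fp}\delta_i$ with $[D,\delta_i]=i\delta_i$. By
(\ref{eq:vanish}), there is $u_0\in A_N$ such that
\begin{align}\label{eq:delta}
\delta\equiv\delta_0+\ad u_0 \mod F^4.
\end{align}

\textit{Step 2. Nilpotence of $\delta_0$.}
Let $J$ be the radical of $A_N$. For $\eta\in\Hom(M,\Fp)$, the derivation
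$D_\eta(h)=\eta(h)h$ of $kM$ induces a derivation $A_N\to A_N/F^{K-1}$. By
(\ref{eq:vanish}) for $N$, the derivation $[D,D_\eta]$ is inner modulo $F^4$,
so $\varepsilon[D,D_\eta]=0$. Since $D'$ commutes with $D_\eta$, we get
\begin{align*}
\varepsilon D_\eta\delta=\varepsilon\delta D_\eta=0 \quad \text{on } A_N.
\end{align*}
The functionals $\varepsilon D_\eta$ span the dual of $J/J^2$. Hence $\delta$
maps $A_N$ to $J^2$, and by (\ref{eq:delta}) so does $\delta_0$. Also
$\delta_0(g)\in Jg$ for $g\in G$. So $\delta_0$ maps $J^iA$ to $J^{i+1}A$,
and it is nilpotent on any quotient on which it acts.

Let $\overline{A}$ be a quotient of $A/F^4$ on which $D$ and $\delta_0$ act.
For a suitable large $n$, the operator $(D')^{p^n}$ equals $D'$ and
$(D+\delta_0)^{p^n}$ equals $D$. Both $D$ and $\delta_0$ normalize
$\ad A_N$. So Jacobson's formula for the $p$-th power of a sum, applied to
(\ref{eq:delta}), gives
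\begin{align}\label{eq:inner}
D'=D+\ad u \quad\text{on } \overline{A}, \text{ for some } u\in A_N.
\end{align}

\textit{Step 3. The operator $D'$ preserves the filtration.}
In case (b), we have $\chi'(Z')=0$ because $D$ preserves $I(Z)A$, and the
assertion follows. In case (a), let $\fa$ be the smallest $\delta_0$-stable
ideal containing $F^1$. It lies in $JA$, so it is nilpotent. It is
$D$-stable, since $D$ commutes with $\delta_0$. Applying (\ref{eq:delta}) and
(\ref{eq:inner}) to $A/\fa^2$, we see that $F^1+\fa^2$ is $\delta_0$-stable.
Hence $\fa=F^1+\fa^2$, so $\fa=F^1$. Therefore $D'$ preserves
$\varphi^{-1}(F^1)$ and its powers. In both cases $D'$ now acts on $A$.

\textit{Step 4. Removal of the inner part.}
We use (\ref{eq:inner}) for $\overline{A}=A/F^4$. It shows that $(D')^p-D'$
is inner. Applying $\varepsilon$, we find that $\chi'$ takes values in $\Fp$,
so $(D')^p=D'$. Put $\nabla(x)=D(x)+ux$. For $x\in\overline{A}$ and
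$y\in\overline{A}_N$, we have
\begin{align*}
\nabla(xy)=D'(x)y+x\nabla(y),\quad \nabla(yx)=\nabla(y)x+yD(x).
\end{align*}
These identities persist if $\nabla$ is replaced by $\nabla^{p^n}$. For large
$n$, the latter is diagonalizable on the local ring $\overline{A}_N$ after
enlarging $k$. So it has an eigenvector $y$ which is a unit. The identities
then give $D'(yxy^{-1})=yD(x)y^{-1}$. After composing $\varphi$ with
conjugation by a unit of $A_N$, we may assume that $\delta(A)\subset F^4$.

\textit{Step 5. Removal of the remainder.}
Let $\mathcal{E}_j$ be the space of operators on $A$ which map each $F^n$ to
$F^{n+j}$. We have $\delta\in\mathcal{E}_3$. Suppose that
$\delta\in\mathcal{E}_j$ with $j\ge3$, and put $\xi=\sum_{i\ne0}\delta_i/i$.
Since $3p\ge K$, the sum $\exp\xi=\sum_{i<p}\xi^i/i!$ is a $P$-graded
automorphism of $A$, and
\begin{align*}
(\exp\xi)D'(\exp\xi)^{-1}\equiv D+\delta_0 \mod \mathcal{E}_{2j}.
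\end{align*}
Taking $p$-th powers gives $\delta_0\equiv\delta_0^p\equiv0$ modulo
$\mathcal{E}_{2j}$. So composing $\varphi$ with $\exp \xi$ replaces $j$ by
$2j$. After finitely many steps we have $D'=D$. Then each $\varphi(h)$ is
homogeneous for the grading by $G/\ker\chi$, and its degree defines the
required surjection from $H$. Conditions (a) and (b) are preserved.
\end{proof}

\subsection{Vanishing of cocycles}
We use the following identity for a cocycle $f$:
\begin{align}\label{eq:cocycle}
(x-1)f(y)=y f(y^{-1}xy)-f(x).
\end{align}

\begin{lem}\label{lem:van1}
Suppose that $Z=B$ is elementary abelian, that $K=p+5$, and that $\chi$
vanishes on $C_N(B)$. Then the maps (\ref{eq:vanish}) are zero.
\end{lem}
\begin{proof}
Let $f$ be a cocycle, and put $I=I(B)$. As a $B$-module, $V$ is a direct sum
of modules $(kB/I^{p+4})g$, on which $b\in B$ acts as multiplication by
$[b,g]$. Consider one component of $f|_B$, and choose $b$ with
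$z=[b,g]\neq1$. From $b^p=1$ we get $(z-1)^{p-1}f(b)=0$, so
$f(b)\in(z-1)+I^5$. After subtracting a coboundary, $f(b)\in I^5$. For any
$c\in B$ we then have $(z-1)f(c)=([c,g]-1)f(b)\in I^6$, so $f(c)\in I^5$ by
(\ref{eq:div}). Thus we may assume that $f(B)\subset F^5$. Now
(\ref{eq:cocycle}) with $x\in B$ and (\ref{eq:div}) give
$f(\Gamma)\subset F^4$.
\end{proof}

\begin{lem}\label{lem:van2}
Suppose that $\Omega_1(N)\subset Z\subset Z(N)$, that $K=p$, and that $\chi$
vanishes on the essential elements of $N$. Then the maps (\ref{eq:vanish})
are zero.
\end{lem}
\begin{proof}
Put $B=\Omega_1(N)$ and $I=I(B)$. Let $g\in N$ satisfy $\chi(g)\neq0$. Then
$r=r(g)\ge2$. By Definition~\ref{defi:ess}, Lemma~\ref{lem:power} and
(\ref{eq:rank}), there is $y\in X_g$ with $b=[y,g]\neq1$ and $r(y)\le r$.
Choose a basis $b_i=[x_i,g]$, $1\le i\le r$, of $B_g$.

First let $f\colon X_g\to kB/I^m$ be a cocycle, where $4\le m\le p-1$ and $x$
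acts as multiplication by $[x,g]$. Its restriction to $C_N(g)$ is an
$X_g$-equivariant homomorphism. Let $U$ be the image of this restriction. By
Lemma~\ref{lem:rank} applied to the element $y$ and the subgroup $C_N(g)$,
\begin{align*}
\dim_{\Fp}(b-1)U\le r(y)\le r.
\end{align*}
If $u\in U$ were not in $I^{m-2}$, then the $r+1$ elements $(b-1)u$ and
$(b-1)(b_i-1)u$ would be linearly independent. Hence $U\subset I^{m-2}$. So
modulo $I^{m-2}$ the cocycle factors through the abelian group $B_g$, and
\begin{align*}
(b_1-1)f(x)\equiv([x,g]-1)f(x_1) \mod I^{m-2}.
\end{align*}
Taking $x=x_2$ shows that $f(x_1)\in(b_1-1)+I^{m-3}$. After subtracting a
coboundary we have $f(x_1)\in I^{m-3}$, and then $f(X_g)\subset I^{m-3}$.

Next let $Y\subset N$ be the stabilizer of the coset $gZ$, and let $f$ be a
cocycle of $Y$ with values in $(kZ/F^{p-1})g$. As an $X_g$-module, this is a
direct sum of modules $kB/I^m$ with $m\le p-1$. So we may assume that
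$f(X_g)\subset F^{p-4}$. The subgroup $X_g$ is normal in $Y$, so
(\ref{eq:cocycle}) and (\ref{eq:div}) give $f(Y)\subset F^{p-5}$.

By Shapiro's lemma, each cocycle $N\to V$ is therefore a coboundary modulo
$F^{p-5}$. Using (\ref{eq:cocycle}) with $x\in N$ and (\ref{eq:div}) once
more, each cocycle $G\to V$ is a coboundary modulo $F^{p-6}\subset F^4$.
\end{proof}

\section{Construction of the common grading}\label{sec:const}
In this section, we fix an isomorphism $\varphi_0\colon kH\to kG$ and prove
Theorem~\ref{intro:grading}. Let $B$ be a maximal elementary abelian normal
subgroup of $G$, and put $C=C_G(B)$. By Lemma~\ref{lem:alperin}, the group
$C$ is $p$-central with $\Omega_1(C)=B$. In particular $B$ is maximal among
all elementary abelian subgroups of $G$.

\subsection{Reduction to $p$-central kernels}
We use three results on cohomology with coefficients in $k$. Let
$\Delta\subset\Gamma$ be finite $p$-groups.
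\begin{itemize}
\item (Quillen~\cite{Qu}) The $H^*(\Gamma)$-module $H^*(\Delta)$ is finitely
generated. Its support is the union of the supports $V_E$ of $H^*(E)$, where
$E\subset\Delta$ is elementary abelian. Each $V_E$ is irreducible, of
dimension equal to the rank of $E$. We have $V_{E_1}\subset V_{E_2}$ if and
only if $E_1$ is $\Gamma$-conjugate to a subgroup of $E_2$.
\item (Duflot~\cite{Du}) The depth of $H^*(\Delta)$ is at least the rank of
$Z(\Delta)$.
\item (Carlson~\cite{Ca}) If $H^*(\Delta)$ has depth at least $s$, then no
non-zero class restricts to zero on the centralizers of all elementary
abelian subgroups of rank $s$.
\end{itemize}

\begin{prop}\label{prop:first}
After enlarging $k$, there is a comparison $\varphi\colon kH\to kG/F_B^{p+5}$
over $G/C$ which agrees with $\varphi_0$ modulo $F_B^1$, up to an inner
automorphism. The kernel $C'$ of $H\to G/C$ is $p$-central, and
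$B'=\Omega_1(C')$ is a maximal elementary abelian subgroup of $H$.
\end{prop}
\begin{proof}
The map $\varphi_0$ gives a comparison of kind (a) with $N=G$. As long as
$N\ne C$, there is a non-zero $G$-invariant $\chi\colon N/C\to\Fp$, and we
apply Proposition~\ref{prop:refine} and Lemma~\ref{lem:van1}. This produces
$\varphi$. In particular $\varphi_0$ maps $I(C')kH$ onto $I(C)kG$. So it
identifies
\begin{align*}
H^*(C')=\Ext^*_{kH}(k,k[H/C']) \quad\text{and}\quad
H^*(C)=\Ext^*_{kG}(k,k[G/C])
\end{align*}
as modules over $H^*(H)\cong H^*(G)$. The second module has support $V_B$,
which is an irreducible component of the spectrum of $H^*(G)$. Its depth is
at least the rank $s$ of $B$.

It follows that the maximal elementary abelian subgroups of $C'$ are
$H$-conjugate, have rank $s$, and are maximal in $H$. By
Lemma~\ref{lem:alperin}, one of them is normal in $H$. So there is only one,
and it equals $B'$. By Carlson's theorem, $H^1(C')\to H^1(C_{C'}(B'))$ is
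injective. Hence $B'$ is central in $C'$.
\end{proof}

\subsection{Comparison of the centers}
Put $Z=Z(C)$ and $Z'=Z(C')$.

\begin{lem}\label{lem:center}
The map $\varphi$ induces an isomorphism $kH/F^p_{Z'}\to kG/F^p_Z$. This
isomorphism and its inverse define comparisons of kind (b).
\end{lem}
\begin{proof}
Apply Proposition~\ref{prop:first} to $\varphi_0^{-1}$ and $B'$. We obtain a
$p$-central normal subgroup $C''\subset G$ such that $\varphi_0$ maps
$I(C_H(B'))kH$ onto $I(C'')kG$. As $C'\subset C_H(B')$, we have
$C\subset C''$. Then $B$ is central in $C''$, so $C''=C$ and $C'=C_H(B')$.
Thus the situation is symmetric in $G$ and $H$.

Let $z'\in Z'$. The element $\varphi(z')$ is central in $kC/F_B^{p+5}$. For
each $g\in C\setminus Z$, there is $x\in C$ with $1\ne[x,g]\in B$. So by
(\ref{eq:div}) we can write
\begin{align}\label{eq:z}
\varphi(z')=z_0+z_1,\quad z_0\in kZ,\quad z_1\in F_B^{p-1}.
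\end{align}
Therefore $\varphi_0(I(Z')kH)\subset I(Z)kG$. By symmetry this is an
equality, and $|Z|=|Z'|$. The map $z'\mapsto z_0$ defines an algebra
homomorphism $kZ'\to kZ/I(B)^2kZ$. The image of $I(Z')$ generates the maximal
ideal, so this map is surjective. By Lemma~\ref{lem:ulm}, we have
$Z\cong Z'$.

Let $q>1$ be the order of $z'$. The summands in (\ref{eq:z}) commute and
$z_1^q=0$, so $(z_0-1)^q\in F^{p+5}_B\subset F^p_Z$. Hence $z_0-1$ only
involves monomials of weight at least $1/q$. It follows that
$\varphi(F^n_{Z'})\subset F^n_Z$ for all $n$. For $n\le p$, the surjection
$kH/F^n_{Z'}\to kG/F^n_Z$ is bijective, since $Z\cong Z'$ and $|G|=|H|$.
\end{proof}

\subsection{Reduction to kernels of cyclic type}
\begin{thm}\label{thm:grading}
After enlarging $k$, there are normal subgroups $N\subset G$ and $M\subset H$
of cyclic type with
\begin{align*}
\Omega_1(N)\subset Z\subset Z(N),\quad \Omega_1(M)\subset Z'\subset Z(M),
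\end{align*}
an identification $G/N=H/M=P$, and an isomorphism of $P$-graded algebras
$kH/F^p_{Z'}\cong kG/F^p_Z$.
\end{thm}
\begin{proof}
We start from Lemma~\ref{lem:center}, with $N=C$ and $M=C'$. Suppose that $N$
is not of cyclic type. By Proposition~\ref{prop:ess}, its essential elements
generate a proper subgroup. This subgroup is normal in $G$ and contains $Z$.
Take a non-zero $G$-invariant $\chi\colon N\to\Fp$ vanishing on it. By
Proposition~\ref{prop:refine} and Lemma~\ref{lem:van2}, we may replace $N$
and $M$ by subgroups of index $p$. The new isomorphism and its inverse are
again comparisons of kind (b). If $M$ is not of cyclic type, we argue with
the inverse. This process terminates.
\end{proof}

\section{Twisted group algebras}\label{sec:twist}
In this section, we study isomorphisms between reductions of twisted group
algebras over cyclotomic rings.

\subsection{Twisted groups}
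Let $\mu$ be the group of $p^n$-th roots of unity, let $\oO=W(k)[\mu]$, and
put $\pi=\zeta_p-1$. We set
\begin{align*}
R_m=\oO/\pi^m\oO,\quad R=R_{p-1}=\oO/p\oO,\quad a=p-3.
\end{align*}
For $2\le m\le p-1$, the ring $R_m$ is a truncated polynomial algebra over
$k$, and $\mu$ embeds in $R_m^{\times}$. To \textit{enlarge} $\oO$ is to
enlarge $k$ and increase $n$. Each element of $R_m$ becomes a $p$-th power
when $n$ is increased. So, after enlarging $\oO$, a homomorphism from a
subgroup of an abelian $p$-group to $R_m^{\times}$ or to $\mu$ extends to the
whole group. We make such enlargements when needed.

Fix a group $P$. A \textit{twisted group} is a central extension
\begin{align*}
1\to\mu\to\hG\to G\to1
\end{align*}
together with a surjection $G\to P$. It is replaced by its push-out when
$\oO$ is enlarged. We write $N$ for the kernel of $G\to P$, $\hN$ for its
preimage, and $\hS=Z(\hN)$, $S=\hS/\mu$. For a second twisted group $\hH$,
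the corresponding groups are $M$, $\hM$, $\hS'$, $S'$. We call $\hG$
\textit{special} if $\hN$ is of cyclic type.

Let $\oO[\hG]$ be the quotient of the group ring of $\hG$ in which the two
copies of $\mu$ are identified. It is a $P$-graded algebra, free of rank
$|G|$ over $\oO$. We define $R_m[\hG]$ in the same way. These algebras carry
the trace $\tau$ given by $\tau(x)=x$ for $x\in\mu$ and $\tau(x)=0$ for
$x\in\hG\setminus\mu$. On $\oO[\hG]$, it is $|G|^{-1}$ times the trace of the
regular representation.

\begin{lem}\label{lem:det}
Let $2\le j\le m\le \min(2j,p-1)$. Suppose that $w\in R_m[\hG]$ is a product
of commutators of units, and is congruent to a scalar modulo $\pi^j$. Then
$\tau(w)\in\mu$.
\end{lem}
\begin{proof}
Lift $w$ to a product of commutators in $\oO[\hG]^{\times}$. Write the lift as
$c(1+\kappa)$, where $c\in\oO$ has residue class $1$, $\tau(\kappa)=0$ and
$\kappa\equiv0 \bmod\pi^j$. Its determinant in the regular representation is
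$1$, so
\begin{align*}
\log c=-\tau(\log(1+\kappa))\in\pi^{2j}\oO.
\end{align*}
Hence $c\in\mu\cdot(1+\pi^{2j}\oO)$.
\end{proof}

\subsection{Surface sums}
For $d\ge1$ and $\sigma\in P^{2d}$, we define
\begin{align*}
\Theta(\hG,\sigma)=\sum\tau\big([\hat{x}_1,\hat{y}_1]\cdots
[\hat{x}_d,\hat{y}_d]\big)\in\oO.
\end{align*}
The sum is over the lifts $(x_1,y_1,\ldots,x_d,y_d)\in G^{2d}$ of $\sigma$,
and the hats denote arbitrary lifts to $\hG$. Let $Y(\hG)$ be the set of
$G$-invariant homomorphisms $\psi\colon\hS\to\mu$ which are the identity on
$\mu$. For such $\psi$, the group $\hG_\psi=\hG/\ker\psi$ is a twisted group
with quotient $G/S$. It is special if $\hG$ is.

\begin{lem}\label{lem:theta}
(i) If $\oO[\hG]$ and $\oO[\hH]$ become isomorphic as $P$-graded algebras over
$\overline{\mathbb{Q}}_p$, then $\Theta(\hG,\sigma)=\Theta(\hH,\sigma)$.

(ii) If the entries of $\sigma$ generate $P$, then
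\begin{align*}
\Theta(\hG,\sigma)=|S|^{2d-1}\sum_{\psi\in Y(\hG)}\Theta(\hG_\psi,\sigma).
\end{align*}
\end{lem}
\begin{proof}
(i) A graded isomorphism preserves $\tau$. So for each $\rho\in P$ it
preserves the tensor $\sum_{x\mapsto\rho}\hat{x}\otimes\hat{x}^{-1}$, which is
formed from dual bases for the trace form. The sum $\Theta$ is a contraction
of these tensors.

(ii) Fix a lift of $\sigma$ to $\hG$, and let $w$ be its product of
commutators. Its translates by $S^{2d}$ contribute to the sum only if
$w\in\hS$. In that case $\sigma$ makes $\hS$ a module over the fundamental
group $\Pi$ of a closed oriented surface of genus $d$. Translation by
$s\in S^{2d}$ multiplies $w$ by $\partial(s)$, where
$\partial\colon S^{2d}\to\hS$ is a homomorphism with cokernel $H^2(\Pi,\hS)$.
The image of $\partial$ lies in $[\hS,\hG]$, and equals it by Poincar\'e
duality. On $\hS$, the function $\tau$ is the average of the $|S|$ characters
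which are the identity on $\mu$. So the translates contribute
$|S|^{2d-1}\sum_{\psi\in Y(\hG)}\psi(w)$.
\end{proof}

\subsection{Matching of central characters}\label{subsec:match}
Let $\hG$ and $\hH$ be special, and let
\begin{align}\label{eq:iota}
\iota\colon R_a[\hH]/\fri'\stackrel{\cong}{\to}R_a[\hG]/\fri
\end{align}
be an isomorphism of $P$-graded $R_a$-algebras. We allow two cases.
\begin{itemize}
\item The \textit{exact case}: $\fri=0$ and $\fri'=0$.
\item The \textit{initial case}: $\hG=G\times\mu$, $\hH=H\times\mu$, and
$\iota$ is the scalar extension of an isomorphism with the properties stated
in Theorem~\ref{thm:grading}. So $\fri=F^p_Z$ and $\fri'=F^p_{Z'}$.
\end{itemize}

\begin{defi}
Put $T=\hS\cap[\hG,\hG]$. A point of $\hG$ is a $G$-invariant homomorphism
$\psi\colon\hS\to R_a^{\times}$ which is the identity on $\mu$ and satisfies
$\psi(T)\subset\mu$. Its type is the restriction $\psi|_T$.
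\end{defi}

Each type is represented by exactly
\begin{align}\label{eq:number}
|\hS/\mu T|=|G^{ab}|/|(G/S)^{ab}|
\end{align}
elements of $Y(\hG)$. For $\psi\in Y(\hG)$, the number
$\Theta(\hG_\psi,\sigma)$ only depends on the type of $\psi$.

For a point $\psi$, let $A_\psi$ be the quotient of $R_a[\hG]$ by the
relations $s=\psi(s)$, $s\in\hS$. The point $\psi$ is the product of some
$\psi_0\in Y(\hG)$ and the restriction of a homomorphism $G\to R_a^{\times}$.
So $A_\psi\cong R_a[\hG_{\psi_0}]$, and $A_\psi$ has a trace $\tau$. In the
initial case, $(\psi(z)-1)^q=0$ for $z\in Z$ of order $q$. So $\psi$ maps a
monomial of weight $w$ to an element of $\pi$-adic valuation at least $wa$.
In particular $\fri$ maps to zero in $A_\psi$. We obtain a homomorphism
$\iota_\psi\colon R_a[\hH]\to A_\psi$, and set
\begin{align*}
\psi'=\tau\circ\iota_\psi|_{\hS'}.
\end{align*}

\begin{prop}\label{prop:match}
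The map $\psi'$ is a point of $\hH$, and $\psi\mapsto\psi'$ induces a
bijection between the types of $\hG$ and those of $\hH$. If points exist,
then $|S|=|S'|$, and the numbers (\ref{eq:number}) for $\hG$ and $\hH$
coincide.
\end{prop}
\begin{proof}
We first show that a central element of $R_a[\hN]/\fri$ becomes a scalar
modulo $\pi^{a-1}$ in $A_\psi$. Let $f\hat{g}$, with $f\in R_a[\hS]$, be its
component on a coset $\hS\hat{g}\neq\hS$. By Lemma~\ref{lem:cyclic} (i), we
have $(b-1)f\in\fri$ for some $b\in T$ of order $p$. In the initial case,
(\ref{eq:div}) gives $f\in F^{p-1}_Z$, so $\psi(f)$ has valuation at least
$a(p-1)/p>a-1$. Consider the exact case. If $b\in\mu$, then $\pi^{a-1}$
divides $f$. If $b\notin\mu$, then $(b-1)^{p-1}$ divides $f$, and $\psi(f)=0$
because $\psi(b)$ is a $p$-th root of unity in $\mu$.

So $\iota_\psi(\hS')$ consists of scalars modulo $\pi^{a-1}$. As
$2(a-1)\ge a$, the map $\psi'$ is a homomorphism. It is invariant since
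$\tau$ is a trace, and it is a point by Lemma~\ref{lem:det}. Let $\psi''$ be
the point of $\hG$ obtained from $\psi'$ and $\iota^{-1}$. The maps
$\iota^{-1}$ and $\iota$ induce surjections
\begin{align}\label{eq:surj}
A_{\psi''}/\pi^{a-1}\to A_{\psi'}/\pi^{a-1}\to A_\psi/\pi^{a-1},
\end{align}
whose composite is induced by the identity. Hence
$\psi''\equiv\psi \bmod\pi^{a-1}$, and both maps are isomorphisms. In
particular $\psi''$ and $\psi$ have the same type.

Next we show that the type of $\psi'$ only depends on that of $\psi$. Let
$\eta\colon\hS/\mu T\to R_a^{\times}$ be a homomorphism, and let $s_i$ be a
basis of the abelian group $\hS/\mu T$. For $\lambda$ in any finite extension
of $k$, the formula
\begin{align*}
\eta_\lambda(s_i)=1+\lambda(\eta(s_i)-1)
\end{align*}
again defines a homomorphism, since $R_a$ has characteristic $p$. For
$s\in\hS'\cap[\hH,\hH]$, the value $(\psi\eta_\lambda)'(s)$ is a polynomial in
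$\lambda$. It lies in the finite set $\mu$ for all $\lambda\in\overline{k}$,
so it is constant. Comparing $\lambda=0$ and $\lambda=1$ proves the claim.
The same holds for $\iota^{-1}$, so we obtain a bijection on types.

Finally we reduce modulo the maximal ideal of $\oO$. From (\ref{eq:iota}) we
get $|G^{ab}|=|H^{ab}|$. In the initial case this uses Lemma~\ref{lem:ulm} in
both directions, as the image of $F^p_Z$ in $k[G^{ab}]$ lies in
$F^2(k[G^{ab}])$. From (\ref{eq:surj}) we get $k[G/S]\cong k[H/S']$. The last
assertion follows.
\end{proof}

\subsection{The case of a scalar center}
The next proposition is where the full strength of the assumption $p\ge17$ is
used, in the form $a>12$.

\begin{prop}\label{prop:hensel}
In the exact case, suppose that $\hS=\mu$. Then $\oO[\hG]$ and $\oO[\hH]$
become isomorphic as $P$-graded algebras over $\overline{\mathbb{Q}}_p$.
\end{prop}
\begin{proof}
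Choose a normalized section $g\mapsto\hat{g}$, with cocycle $\alpha$. Lift
$\iota^{-1}(\hat{g})$ to homogeneous units $u_g\in\oO[\hH]$. They form a
basis. Suppose that, for some $m\ge a$,
\begin{align}\label{eq:approx}
u_gu_h=\alpha_m(g,h)\big(1+\pi^m c(g,h)\big)u_{gh},
\end{align}
where $c(g,h)\in\oO[\hM]$, $\alpha_m(g,h)\in\oO$ and
$\alpha_m\equiv\alpha \bmod\pi^a$. This holds for $m=a$. Conjugation by the
$u_g$ defines an action of $G$ on $R_m[\hM]$, which permutes the lines
$R_mu_x$ for $x\in N$. Let $V$ be the sum of the lines with $x\ne1$. We claim
that
\begin{align}\label{eq:six}
\pi^6H^2(G,V)=0.
\end{align}

Let $1\neq x\in N$, $\ell=R_mu_x$ and $\Delta=C_N(x)$. By
Lemma~\ref{lem:cyclic} (i), there is $\hat{y}\in\hN$ such that $[\hat{y},\hN]$
is cyclic and $\zeta=[\hat{y},\hat{x}]\in\mu$ has order $p$. Its image $y$
lies in $\Delta$. The group $\Delta_1=[y,N]\cap\Delta$ is cyclic and normal in
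$\Delta$, and $y$ is central in $\Delta/\Delta_1$. A generator of $\Delta_1$
acts on $\ell$ by a scalar which is congruent to a root of unity modulo
$\pi^a$. If this root is not $1$, then $\pi$ kills all $H^j(\Delta_1,\ell)$.
Otherwise we note that $y$ acts on $\Delta_1$ by a power congruent to $1$
modulo $p$. The periodic resolution then shows that $y$ acts on
$H^j(\Delta_1,\ell)$ by a scalar congruent to $\zeta$ modulo $\pi^2$. Central
elements act trivially on cohomology, so in both cases $\pi$ kills all
\begin{align*}
H^i(\Delta/\Delta_1,H^j(\Delta_1,\ell)).
\end{align*}
By the Hochschild--Serre spectral sequence, $\pi^{j+1}$ kills
$H^j(\Delta,\ell)$. The same spectral sequence for $\Delta\lhd C_G(x)$ shows
that $\pi^{1+2+3}$ kills $H^2(C_G(x),\ell)$. So (\ref{eq:six}) follows from
Shapiro's lemma.

By associativity in (\ref{eq:approx}), the coboundary of $c$ is scalar modulo
$\pi^m$. So the component $c_V$ of $c$ in $V$ is a cocycle, and
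$\pi^6c_V=\partial f$ for a normalized cochain $f$. Lift $f$ to $\oO[\hM]$
and replace $u_g$ by $(1-\pi^{m-6}f(g))u_g$. After absorbing the scalar
component of $c$ into $\alpha_m$, we obtain (\ref{eq:approx}) with
$2m-12>m$ in place of $m$.

In the limit, $\oO[\hH]$ is identified, as a graded algebra, with the twisted
group algebra of $G$ for a cocycle $\alpha_\infty\equiv\alpha \bmod\pi^a$. The
class of $\alpha_\infty/\alpha$ in
\begin{align*}
H^2(G,\overline{\mathbb{Q}}_p^{\times})
=\Hom(H_2(G,\mathbb{Z}),\overline{\mathbb{Q}}_p^{\times})
\end{align*}
takes values in the torsion free group $1+\pi^a\oO$. Hence it is trivial.
\end{proof}

\section{Character degrees}\label{sec:degree}
The isomorphisms (\ref{eq:surj}) hold only modulo $\pi^{a-1}$, so they cannot
be iterated indefinitely. In this section, we show how to keep the precision
$\pi^a$, and deduce the main theorem.

\subsection{Liftable isomorphisms}
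\begin{defi}
An isomorphism $\iota\colon R_a[\hH]\to R_a[\hG]$ as in the exact case is
liftable if there are a special twisted group $\hH_0$, a surjection
$\hH_0\to\hH$ compatible with $\mu$ and $P$, and a homomorphism of $P$-graded
$R$-algebras $\varphi\colon R[\hH_0]\to R[\hG]$ whose reduction modulo $\pi^a$
is the composite $R_a[\hH_0]\to R_a[\hH]\to R_a[\hG]$.
\end{defi}

\begin{lem}\label{lem:lift}
Suppose that $\iota$ is liftable, or that we are in the initial case. Let
$\psi\in Y(\hG)$, and let $\theta\in Y(\hH)$ have the same type as $\psi'$.
Then there is a liftable isomorphism $R_a[\hH_\theta]\to R_a[\hG_\psi]$.
\end{lem}
\begin{proof}
In the initial case, put $\hH_0=\hH$. In both cases, let $L\subset\hM_0$ be
the preimage of $\hS'$. We construct a graded homomorphism
\begin{align*}
\varphi_\psi\colon R[\hH_0]\to R[\hG_\psi]
\end{align*}
which lifts $\iota_\psi$, such that $\varphi_\psi(L)$ consists of scalars
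modulo $\pi^a$.

Consider the initial case. If $\zeta$ is a root of unity of order $q>1$, then
$\zeta-1$ has $\pi$-adic valuation $p/q$. So $\psi$ maps $F_Z^{p-1}$ to zero
in $R[\hG_\psi]$. Therefore the given isomorphism over $k$ induces
$\varphi_\psi$. By the first paragraph of the proof of
Proposition~\ref{prop:match}, it maps $L$ to scalars.

In the liftable case, let $\varphi_\psi$ be induced by $\varphi$. Let
$\fj\subset R[\hN]$ be the ideal generated by $b-1$ for
$b\in\Omega_1(\hS)$. It contains $\pi$, and its image in $R[\hG_\psi]$ is
divisible by $\pi$. The algebra $R[\hN]$ is free over the central subalgebra
$k[\Omega_1(\hS)]/(\pi^{p-1})$, which agrees with a polynomial ring in degrees
less than $p-1$. So (\ref{eq:div}) holds for the powers $\fj^m$ with
$m\le p-1$. Let $E\colon R[\hN]\to R[\hS]$ be the projection along the other
cosets. It is $R[\hS]$-linear and satisfies $E(xy)=E(yx)$. By
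Lemma~\ref{lem:cyclic} (i), for $m\le p-1$ we have
\begin{align}\label{eq:central}
x\text{ is central in }R[\hN]/\fj^m \quad\Longrightarrow\quad
x-E(x)\in\fj^{m-1}.
\end{align}

For $l\in L$, the element $\varphi(l)$ is central in $R[\hN]$ modulo $\pi^a$.
So we can write
\begin{align*}
\varphi(l)=E(\varphi(l))(1+\kappa(l)),\quad E(\kappa(l))=0,\quad
\kappa(l)\in\fj^{a-1}.
\end{align*}
Since $2(a-1)\ge p-1$, the map $\kappa\colon L\to R[\hN]/\fj^{p-1}$ is a
homomorphism to an additive group of exponent $p$. So it kills $\Phi(L)$. It
is equivariant for conjugation by $\hM_0$, and $\varphi(\hM_0)$ spans
$R[\hN]$. Now we use Lemma~\ref{lem:cyclic} (ii). For $l\in[L,\hM_0]$, it
shows that $\kappa(l)$ is central modulo $\fj^{p-1}$, so
$\kappa(l)\in\fj^{p-2}$ by (\ref{eq:central}). Hence for every $l\in L$ the
element $\kappa(l)$ is central modulo $\fj^{p-2}$, and so
$\kappa(l)\in\fj^{p-3}=\fj^a$. Thus $\varphi_\psi$ has the stated property.

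In both cases, $\tau\circ\varphi_\psi|_L$ is a homomorphism $L\to R^{\times}$,
because $2a\ge p-1$. Modulo $\pi^a$ it is the pull-back of $\psi'$. By
Lemma~\ref{lem:det}, it maps $L\cap[\hH_0,\hH_0]$ to $\mu$. So on this
subgroup, and on $\mu$, it agrees with the pull-back of $\theta$. The ratio
of the two homomorphisms therefore extends to a homomorphism
$\eta\colon\hH_0/\mu\to R^{\times}$. The map
\begin{align*}
R[\hH_0]\to R[\hG_\psi],\quad h\mapsto\eta(h)^{-1}\varphi_\psi(h)
\end{align*}
induces a surjection $R_a[\hH_\theta]\to R_a[\hG_\psi]$. This is an
isomorphism since $|S|=|S'|$, and it is liftable by construction.
\end{proof}

\begin{prop}\label{prop:theta}
Suppose that $\iota$ is liftable, or that we are in the initial case. Then
$\Theta(\hG,\sigma)=\Theta(\hH,\sigma)$ for all $d\ge 1$ and
$\sigma\in P^{2d}$.
\end{prop}
\begin{proof}
We use induction on $|N|$. The hypotheses are preserved if $P$ is replaced by
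a subgroup and all the groups by its preimages. So we may assume that the
entries of $\sigma$ generate $P$.

Suppose that $S=1$. In the initial case this forces $N=M=1$, so we are in the
exact case in any event. Then we apply Proposition~\ref{prop:hensel} and
Lemma~\ref{lem:theta} (i).

Suppose that $S\neq1$. By Lemma~\ref{lem:lift} and the induction hypothesis,
we have $\Theta(\hG_\psi,\sigma)=\Theta(\hH_\theta,\sigma)$ whenever the types
of $\psi\in Y(\hG)$ and $\theta\in Y(\hH)$ correspond. The assertion now
follows from Proposition~\ref{prop:match} and Lemma~\ref{lem:theta} (ii). If
there are no points, then both sides are zero.
\end{proof}

\subsection{Proof of the main theorem}
\begin{thm}\label{thm:main}
Let $k$ be any field of characteristic $p\ge17$, and let $G$, $H$ be finite
$p$-groups with $kG\cong kH$. Then $\mathbb{C}G\cong\mathbb{C}H$.
\end{thm}
\begin{proof}
The isomorphisms between the two group algebras form a non-empty scheme of
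finite type over $\Fp$. So we may assume that $k$ is finite.
Theorem~\ref{thm:grading} then puts us in the initial case. The sum of
$\Theta(G\times\mu,\sigma)$ over all $\sigma\in P^{2d}$ is the number of
solutions of $[x_1,y_1]\cdots[x_d,y_d]=1$ in $G$. By the Frobenius--Mednykh
formula~\cite{Me}, this number is
\begin{align*}
|G|^{2d-1}\sum_{\chi\in\mathrm{Irr}(G)}\chi(1)^{2-2d}.
\end{align*}
By Proposition~\ref{prop:theta}, it is the same for $G$ and $H$, for every
$d\ge1$. By the Vandermonde determinant, $G$ and $H$ have the same number of
irreducible characters of each degree.
\end{proof}

\subsection{Nilpotent blocks}
The blockwise form of the modular isomorphism problem asks which properties
of a block are determined by its Morita equivalence class in characteristic
$p$ (cf.~\cite{NS}). Theorem~\ref{thm:main} has the following consequence.

\begin{cor}\label{cor:block}
Let $k$ be an algebraically closed field of characteristic $p\ge17$. If two
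nilpotent blocks of arbitrary finite groups are Morita equivalent as
$k$-algebras, then they have the same number of ordinary irreducible
characters of each height.
\end{cor}
\begin{proof}
By Puig~\cite{Pu}, a nilpotent block with defect group $G$ is a matrix algebra
over $kG$. So the defect groups $G$, $H$ of the two blocks satisfy
$kG\cong kH$. By Brou\'e--Puig~\cite{BP}, the number of characters of height
$i$ in such a block is the number of $\chi\in\mathrm{Irr}(G)$ with
$\chi(1)=p^i$.
\end{proof}

\end{document}
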